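# The Gaiotto conjecture for F(4) and G(3), by deformation from level zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finkelberg, Travkin and Yang proved Gaiotto's conjecture for the quantum supergroup F(4) at transcendental level. We extend their theorem to level zero and to its formal neighbourhood. We prove the same results, including the conjecture at generic level, for G(3), whose geometric model is not of cotangent type.

## 1. Introduction

### Setting

Let $O=\mathbb C[[t]]$ and $F=\mathbb C((t))$. Let $\mathfrak s=\mathfrak m\oplus V$ be one of the two Lie superalgebras below. Its even part $\mathfrak m$ is the Lie algebra of $M=\check G\times SL_2$.

| $\mathfrak s$ | $G$ | nilpotent $e\in\mathfrak g$ | $H$ | $M$ | $V$ |
|---|---|---|---|---|---|
| F(4) | $PSp_6$ | Jordan type $(3,3)$ | $PGL_2$ | $Spin_7\times SL_2$ | $\mathbb C^8\otimes\mathbb C^2$ |
| G(3) | $G_2$ | short root vector | $SL_2$ | $G_2\times SL_2$ | $\mathbb C^7\otimes\mathbb C^2$ |

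Here $H$ is the centralizer of an $\mathfrak{sl}_2$-triple $(e,h,f)$. The grading $\mathfrak g=\bigoplus\mathfrak g_j$ by $h$ defines a parabolic subgroup $LU$. Let $N\subset U(F)$ have Lie algebra $\mathfrak g_1(O)\oplus\mathfrak g_{\ge2}(F)$, and put
$$\Gamma=H(O)\ltimes N,\qquad \chi(u)=\operatorname{Res}\,(f,\log u)\,dt\quad(u\in N).$$

Let $\mathcal L$ be the determinant bundle of the adjoint representation on $\mathrm{Gr}=G(F)/G(O)$. Let $\mathcal C_\kappa$ be the dg-category of locally compact, $(\Gamma,\chi)$-equivariant, $\mathcal L^\kappa$-twisted D-modules on $\mathrm{Gr}$. "Locally compact" means that the costalks are finite-dimensional and vanish outside finitely many orbits. Coefficients are super vector spaces, and Hom includes odd morphisms. Write $\mathcal A_\kappa$ for the perverse heart and $\star$ for fusion.

These are the categories of [BFT2, §§3.3–3.4]. For F(4) we have $\mathfrak g_1=0$. For G(3), $\mathfrak g_1$ is a symplectic plane, and we have written the Weyl algebra factor in its lattice model.

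The level of $\mathcal L$ is the Killing form $(\,,)$ on coweights. We fix signs so that the monodromy of $t^\lambda$ around $t^\mu$ is $e^{2\pi i\kappa(\lambda,\mu)}$. Normalize the invariant form of $\mathfrak s$ to induce $(\,,)$ on weights of $\check G$, and let $\Omega=\Omega_{\bar0}+\Omega_{\bar1}$ be its Casimir tensor. Other normalizations rescale $\kappa$ by a rational number.

Put $q=e^{\pi i\kappa}$. Let $\mathrm{Rep}_q(\mathfrak s)$ consist of the finite-dimensional $U_q(\mathfrak s)$-modules graded by the weight lattice of $M$.

### Previous results

For F(4), with $\kappa$ and $q$ transcendental, [FTY] proves the braided equivalence, stated for the adjoint supergroup. The generic case of $GL(m|n)$ is proved in [BFT1, TY2]. Level zero is known for $GL(m|n)$ [BFGT, TY1] and for some orthosymplectic supergroups (see [BFT2]).

Travkin and Yang [TY3] recently proved an Iwahori version for cotangent type, which includes F(4), allowing roots of unity under mild conditions. They also indicate spherical consequences. They state the level-zero equivalence as a conjecture (Conjecture 1.1.2), and leave non-cotangent type, which includes G(3), to future work.

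### Results

Let $R=\mathbb C[[\varepsilon]]$. Let $\mathfrak s_R=R\,\mathfrak m\oplus R\sqrt\varepsilon\,V$, so that the bracket of two odd elements is multiplied by $\varepsilon$. Then $\varepsilon\Omega\in\mathfrak s_R^{\otimes2}$. The reduction $\mathfrak s_0$ is the degenerate superalgebra, with $[V,V]=0$. The category $\mathcal C_R$ at formal level $\kappa=\varepsilon$, with heart $\mathcal A_R$, is defined in §3.

**Theorem.** *Let $\mathfrak s$ be F(4) or G(3).*

1. *If $q$ is transcendental, then $\mathcal A_\kappa\simeq\mathrm{Rep}_q(\mathfrak s)$ as braided monoidal categories, and $D^b\mathcal A_\kappa\simeq\mathcal C_\kappa$.*
2. *For every irrational $\kappa$ there is a t-exact equivalence $\mathcal C_\kappa\simeq D^b\mathrm{Rep}(\mathfrak s)$.*
3. *There is a monoidal equivalence $\mathcal A_0\simeq\mathrm{Rep}(\mathfrak s_0)$ taking the braiding to $\mathrm{flip}\circ e^{\pi i\Omega_{\bar1}}$, and $D^b\mathcal A_0\simeq\mathcal C_0$.*
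4. *The category $\mathcal A_R$ is braided equivalent to the category of $\mathfrak s_R$-modules finitely generated over $R$, with braiding $\mathrm{flip}\circ e^{\pi i\varepsilon\Omega}$ and the KZ associator. Moreover $D^b\mathcal A_R\simeq\mathcal C_R$.*

To my knowledge all four parts are new for G(3), and parts 3 and 4 are new for F(4). For F(4), part 1 contains the main equivalence of [FTY]. It adds the full weight lattice and all algebraic irrational $\kappa$; this wider range of levels overlaps with [TY3]. Part 3 is the Koszul dual form of the local equivalence predicted in [BZSV].

We do not treat other rational levels. For the countably many irrational $\kappa$ with $q$ algebraic, we claim only part 2.

The idea of deforming from $\kappa=0$ comes from [FTY], where it is used to prove rigidity. Here it gives the whole equivalence. The main step (§5) computes the Ext-algebra at level zero by a Darboux-type argument. Drinfeld's dequantization then identifies the deformation (§6).

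## 2. Relevant orbits

A point of $\mathrm{Gr}$ is *relevant* if $\chi$ vanishes on its stabilizer in $\Gamma$. Equivariant objects have zero costalks at all other points.

Write $t^k=t^{k\varpi}$, where $\varpi$ is the positive generator of the cocharacter lattice of $H$. Highest weights of $M$ are pairs $x=(\lambda,k)$, with $\lambda$ a dominant coweight of $G$ and $k\ge0$. Let $W_x$ be the corresponding irreducible representation. We also write $x$ for the point $t^kg\,t^\lambda$, with $g\in G$ specified below.

Let $\sigma_0$ be the combination of loop rotation and $h$ that acts on $t^i\mathfrak g_j$ with weight $2i+j$. It preserves $(\Gamma,\chi)$. The group $\tilde H=H\cdot h(\mathbb G_m)$ scales $\chi$ by a character with kernel $H$.

**Lemma 1.** *The points $x$ represent the relevant orbits, each once. Moreover:*

*(a) The stabilizer of $x$ is connected. It is pro-unipotent if $\lambda$ is regular and $k>0$. Some cocharacter of $\tilde H$ scaling $\chi$ with weight one fixes $x$.*

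*(b) $\mathrm{Gr}$ is the union of closed $\Gamma$-stable subsets $Z_0\subset Z_1\subset\cdots$, each containing finitely many relevant orbits. The only one in $Z_0$ is $x=0$.*

*(c) For some cocharacter $\eta$ of $H$, the group $\sigma_0\eta$ fixes $x$ and has only negative weights on $\mathfrak g(F)/(\mathrm{Lie}\,\Gamma+\mathrm{Ad}_x\mathfrak g(O))$.*

*(d) The relevant orbits have a well-ordering that refines the closure order and has the following property. Let $p\in\Gamma t^{k'}$ with $0\le k'\le k$, and let $y\in p\,\overline{\mathrm{Gr}}{}^\lambda$ be relevant. Then $y\le x=(\lambda,k)$. If $y$ is the point $x$, then $pG(O)=t^kG(O)$.*

*Proof.* Let $o$ be the base vertex of the Bruhat–Tits tree of $H(F)$.

*Classification for F(4).* Here $L=(GL_2\times SL_2)/\pm1$, and $g=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ in the second factor. The classification is [FTY, Proposition 3.3.1(a,b)].

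A point of $\mathrm{Gr}_L$ gives two vertices $p_1,p_2$. For $x$, the vertices $o,p_1,p_2$ are the ends of a tripod with centre $t^ko$ and legs $k$, $\lambda_1-\lambda_2$, $2\lambda_3$. The group fixing this tripod is the unit group of an $O$-order modulo scalars, so it is connected. If all legs are positive, it fixes three directions at the centre, so it is pro-unipotent. The cocharacter $h/2$ fixes $x$.

*Classification for G(3).* Let $\alpha$ and $\beta$ be the short and long simple roots. Then $L=GL(\mathfrak g_1)$ and $\mathfrak g_2=\Lambda^2\mathfrak g_1$. The plane $\mathfrak g_1$ has a basis $e_1,e_2$ of weights $\alpha+\beta,\alpha$. Write coweights as pairs $(a,b)$ in this basis. Dominance means $a\ge b\ge0$, and $\varpi=\beta^\vee=(1,-1)$.

Modulo $\exp\mathfrak g_{\ge2}(F)$, a point of $\mathrm{Gr}$ is an affine lattice $v+\Lambda\subset F^2$. The group $\Gamma$ acts through $SL_2(O)\ltimes O^2$. We may assume $\Lambda=t^aOe_1\oplus t^bOe_2$ with $a\ge b$. Conjugating by $\exp v$ shows that $\chi$ vanishes on the Lie algebra of the stabilizer exactly when
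$$z+\langle v,w\rangle-\tfrac12\langle v,Xv\rangle\in O$$
for all $z\in t^{a+b}O$, $w\in\Lambda$ and $X\in\mathfrak{sl}_2(O)$ with $X\Lambda\subset\Lambda$ and $w-Xv\in O^2$.

Taking $X=0$ gives $a+b\ge0$ and $v\in\Lambda^\vee+O^2$. Translate so that $v\in\Lambda^\vee=t^{-b}Oe_1\oplus t^{-a}Oe_2$. The remaining condition is
$$Xv\in\Lambda+O^2\ \Longrightarrow\ \langle v,Xv\rangle\in O .$$
If $v_1\notin O$, it fails for $X:e_1\mapsto v_1^{-1}e_2,\ e_2\mapsto0$. So we may take $v=t^{-k}e_2$ with $\max(0,-b)\le k\le a$. Then $\langle v,Xv\rangle=\pm t^{-2k}X_{12}$, and $X_{12}$ ranges over $t^{\max(k,a-b)}O$. The condition becomes $a-b\ge2k$.

Together these inequalities say exactly that $k\ge0$ and that $\lambda=(a-k,b+k)$ is dominant. The point is $t^kg\,t^\lambda$ with $g=\exp e_2$; when $k=0$ we take $g=1$ instead. Distinct triples $(a,b,k)$ give distinct orbits, since $k$ is the least nonnegative integer with $v+\Lambda\subset t^{-k}O^2$.

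The stabilizer is an extension, by a pro-unipotent group, of
$$\{\gamma\in SL_2(O):\ \gamma_{12}\equiv0 \bmod t^{a-b},\ \ \gamma_{22}\equiv1 \bmod t^{\min(k,b+k)}\}.$$
This group is connected, and it is pro-unipotent if $k>0$ and $b+k>0$. The cocharacter $(1,0)$ fixes $x$. This proves (a).

*(b)* The top graded piece $\mathfrak g_{\rm top}$ is $U$-invariant. Put
$$Z_r=\{y:\ t^r\mathfrak g_{\rm top}(O)\subset\mathrm{Ad}_y\mathfrak g(O)\}.$$
Then $x\in Z_r$ exactly when $\langle\theta,\lambda\rangle+k\le r$, where $\theta$ is the highest root of $G$.

*(c)* Conjugate by $t^{-k}$, and consider
$$\mathfrak a=\mathrm{Ad}_{t^{-k}}\mathrm{Lie}\,\Gamma+\mathrm{Ad}_{gt^\lambda}\mathfrak g(O).$$
It contains $\mathfrak g_{\ge2}(F)$. It also contains the $O$-spans of $\mathrm{Ad}_g\mathfrak b^-$, of the positive Borel subalgebra of $\mathrm{Lie}\,H$ and, for G(3), of $e_1$ (and of $e_2$ if $k=0$). Hence $\mathfrak a\supset\mathfrak g(O)+\mathfrak g_{\ge2}(F)$, which contains all nonnegative weight spaces of $\sigma_0$.

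This settles F(4), and G(3) with $k=0$, because in those cases $\sigma_0$ fixes $gt^\lambda$. For G(3) with $k>0$, use $\sigma_0\beta^\vee$, which fixes $gt^\lambda$. Its only nonnegative weight spaces outside $\mathfrak g(O)+\mathfrak g_{\ge2}(F)$ are $t^{-1}\mathfrak g_\beta$ and $t^{-1}\mathfrak g_{\alpha+\beta}$. Both lie in $\mathfrak a$ since $k>0$.

*(d)* For $y=ul$ with $u\in U(F)$ and $l\in L(F)$, put $\deg y=\mathrm{val}\det(l|\mathfrak g_{\rm top})$. Order the relevant orbits lexicographically by
$$(\deg,\ d(o,p_1),\ d(o,p_2),\ d(p_1,p_2))\quad\text{or}\quad(\deg,\ d(o,\Lambda),\ k),$$
for F(4) and G(3) respectively. These nonnegative integers separate the relevant orbits. The degree can only drop under specialization, and so can the other invariants when the degree is fixed.

On $\overline{\mathrm{Gr}}{}^\lambda$ the degree is at most $\deg t^\lambda$, with equality exactly on $U(O)\overline{\mathrm{Gr}}{}^\lambda_L$. So suppose $y\in p\,U(O)\overline{\mathrm{Gr}}{}^\lambda_L$. The triangle inequality through the vertex $po$ bounds the distances of $y$ by those of $x$. For G(3), the affine lattice of $y$ also lies in $pO^2\subset t^{-k}O^2$. Hence $y\le x$.

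If $y=x$, equality of the distances forces $po=t^ko$. We may then write $p=t^ku$ with $u\in U(F)$. The stabilizer of $gt^\lambda$ in $U(F)$ lies in $U(O)$, so $u\in U(O)$. ∎

## 3. Finite-dimensional models

We use the groups of Mœglin–Waldspurger [MW], in the manner of Raskin [R1]. Let $K_n$ be the pro-unipotent group with Lie algebra
$$\mathfrak k_n=\bigoplus_j t^{n(1-j)}\mathfrak g_j(O).$$
Since $[\mathfrak k_n,\mathfrak k_n]\subset t^n\mathfrak k_n$, the formula for $\chi$ defines a character of $\Gamma_n=H(O)K_n$, trivial on $H(O)$. Write $K_n=K_n^+K_n^-$, according as $j>0$ or $j\le0$. The groups $K_n^+$ increase to $N$, and the groups $K_n^-$ shrink to $1$.

Let $\mathcal D_n$ be the category of all twisted $(\Gamma_n,\chi)$-equivariant D-modules on $\mathrm{Gr}$. Define $\mathcal D_\infty$ likewise, using $\Gamma$.

**Lemma 2.** *For $n\gg0$, the $!$- and $*$-averaging functors $\mathcal D_n\to\mathcal D_{n+1}$ agree up to shift. They are fully faithful and, after a shift, t-exact. The category $\mathcal C_\kappa$ is the union of the subcategories of bounded holonomic complexes with finite-dimensional support.*

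*Proof.* Put $\mathfrak q=\mathfrak k_n+\mathfrak k_{n+1}$ and $\mathfrak r=\mathfrak k_n\cap\mathfrak k_{n+1}$. Since $|j|\le4$, we have $\mathfrak q\subset t^{-3}\mathfrak k_n$ and $\mathfrak r\supset t^5\mathfrak k_n$. So $[\mathfrak q,\mathfrak q]\subset\mathfrak r$ for $n\ge11$. Also $\chi([\mathfrak q,\mathfrak r])=0$.

Thus $\mathfrak q/(\mathfrak r\cap\ker\chi)$ is a central extension of the abelian algebra $\mathfrak k_n/\mathfrak r\oplus\mathfrak k_{n+1}/\mathfrak r$, and both summands are isotropic. Since $\mathrm{ad} f$ is injective in positive degrees, the second summand embeds in the dual of the first. Averaging therefore forgets equivariance for a vector group, the radical of this pairing, and then applies a Fourier transform. This proves the first two assertions.

Averaging over the groups $K_n^-$ gives an equivalence $\mathcal D_\infty\simeq\lim\mathcal D_n$, whose inverse takes the colimit of a compatible system. Passing to left adjoints gives $\mathcal D_\infty=\operatorname{colim}\mathcal D_n$.

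Suppose the orbit of $x$ carries a rank-one equivariant object. For $n\gg0$ the group $K_n^-$ fixes $x$. The $!$- and $*$-extensions from $\Gamma_nx$ are then compatible with averaging. They define objects $\Delta_x$ and $\nabla_x$, and hence $\mathrm{IC}_x$.

A holonomic object with finite-dimensional support is supported on some $Z_r$. Its costalks in $\mathcal D_\infty$ can be computed in a finite model, so it is locally compact. Conversely, induction on orbits shows that every locally compact object is a finite extension of shifts of the $\Delta_x$. ∎

**Constructible coefficients.** We use the Kirillov model [GL, Appendix A]. Consider the affine line bundle
$$\pi:\ (\tilde H\cdot\ker\chi|_{\Gamma_n})\backslash\mathrm{Gr}\longrightarrow(\tilde H\cdot\Gamma_n)\backslash\mathrm{Gr}.$$
Fourier transform identifies $\mathcal D_n$ with $\ker\pi_!$. Equivalently, $\mathcal D_n$ is the quotient of the category of twisted D-modules on the source by the image of $\pi^*$. The quotient functor is t-exact.

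In this form the $\Delta_x$ are regular holonomic. So $\mathcal C_\kappa$ is a category of constructible complexes on $\mathcal L^\times$ with monodromy $q^2$.

Define $\mathcal C_R$ in the same way, with coefficients in $R$ and monodromy $e^{2\pi i\varepsilon}$. Its Ext groups are finitely generated over $R$. The transition functors remain fully faithful and t-exact, by Nakayama's lemma. Call an object *flat* if its derived reduction modulo $\varepsilon$ lies in $\mathcal A_0$. The flat objects are the torsion-free objects of $\mathcal A_R$.

**Lemma 3.** *Let $\kappa=0$.*

*(a) The $\sigma_0$-equivariant Ext groups between the $\mathrm{IC}_x$ are free over $H^*(B\mathbb G_m)=\mathbb C[\hbar]$. They reduce modulo $\hbar$ to the ordinary Ext groups.*

*(b) If $x$ has pro-unipotent stabilizer, then $\mathrm{Ext}^2(\mathrm{IC}_x,\mathrm{IC}_x)$ is spanned by composites $\mathrm{IC}_x\to\mathrm{IC}_y[1]\to\mathrm{IC}_x[2]$.*

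*Proof.* We use purity by contraction, as in [MS]. The objects concerned are finite extensions of shifts of the $\Delta_y$. Choose $n$ so large that this holds in $\mathcal D_n$, and that Lemma 1(c) holds for these $y$ with $\Gamma_n$ in place of $\Gamma$. Only the orbits $\Gamma_ny$ then contribute to Ext.

In the Kirillov quotient, $\mathrm{IC}_x$ is represented by a pure Hodge module $\mathcal F$, the intersection complex of the orbit of $x$ under $\ker\chi|_{\Gamma_n}$. By Lemma 1(c), there is a transversal slice $S$ to $\Gamma_ny$ that is contracted to $y$ by $\sigma_0\eta$. The map
$$\mathbb A^1\times S\to\mathrm{Gr},\qquad (a,s)\mapsto\exp(at^{-1}e)s,$$
is transversal to the orbits of $\ker\chi$. It is equivariant for $\sigma_0\eta$, which acts trivially on $\mathbb A^1$. The contraction principle shows that the $*$- and $!$-restrictions of $\mathcal F$ to $\Gamma_ny$ are pure.

They are therefore sums of shifts of simple objects. By Lemma 1(a), the simple objects on this orbit are the skyscraper at $0\in\mathbb A^1$ and the constant sheaf. The constant sheaf vanishes in the quotient. The self-Ext algebra of the skyscraper in the quotient is $H^*(B\,\mathrm{Stab}_\Gamma y)$, which is pure.

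Write $j_y$ for the inclusion of the orbit. Each group $\mathrm{Ext}^*(j_y^*\mathrm{IC}_x,j_y^!\mathrm{IC}_{x'})$ is thus pure, and free over $H^*(B\,\mathrm{Stab}_\Gamma y)$. By weights, the long exact sequences of the stratification split into short exact sequences. So these groups are the graded pieces of a filtration of $\mathrm{Ext}^*(\mathrm{IC}_x,\mathrm{IC}_{x'})$. The same argument works $\sigma_0$-equivariantly, which proves (a).

For (b), the orbit of $x$ contributes nothing in degree 2. For $y\ne x$, the strict support conditions show that the degree 2 piece is
$$\mathrm{Hom}(j_y^*\mathrm{IC}_x,\,j_y^*\mathrm{IC}_y[1])\otimes\mathrm{Hom}(j_y^*\mathrm{IC}_y,\,j_y^!\mathrm{IC}_x[1]).$$
By the same degeneration, the two factors are quotients of $\mathrm{Ext}^1(\mathrm{IC}_x,\mathrm{IC}_y)$ and $\mathrm{Ext}^1(\mathrm{IC}_y,\mathrm{IC}_x)$. So the composites span every graded piece. ∎

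## 4. Hecke functors and fusion

Put $\mathbf 1=\mathrm{IC}_0$. By Lemma 1(b), $\mathbf 1=\Delta_0=\nabla_0$.

### Hecke functors

Let $\kappa=0$. The Satake category of $G$ acts by convolution on the right. For F(4), the group $H(F)$ normalizes $(N,\chi)$, so the Satake category of $H$ acts on the left.

For G(3), an element $\gamma\in H(F)$ replaces the Lagrangian $\mathfrak g_1(O)$ by $\gamma\mathfrak g_1(O)$. We use the canonical intertwining operators [LL, Theorem 1]. Given two Lagrangians and a square root of their relative determinant, they identify the two categories of invariants. They are transitive, symplectically equivariant, compatible with direct sums and defined in families. Locally each is a composite of two Fourier transforms. For the D-module form of the resulting twisted action, see [R2, §10] and [BFT2, §2.1].

So the Satake category of $H$, twisted by the square root of the determinant, acts on the left. By [FL], its heart is $\mathrm{Rep}(SL_2)$. The highest weight $k$ corresponds to the orbit of $t^k$.

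In both cases we obtain an action $*$ of $\mathrm{Rep}(M)$, where parities absorb the usual sign in the commutativity constraint. The action also exists $\sigma_0$-equivariantly and at moving points of a curve. Put $\mathsf S(W)=W*\mathbf 1$.

For $\gamma\in\mathrm{Gr}_H$, the set $U(F)\gamma$ contains exactly one $N$-orbit on whose stabilizer $\chi$ vanishes. Hence the left action on $\mathbf 1$ identifies the derived (twisted) Satake category of $H$ with the subcategory supported on the orbits $(0,k)$. Thus $\mathsf S(W_{(0,k)})$ is a shift of $\mathrm{IC}_{(0,k)}$, and
$$\begin{gathered}\mathrm{Ext}^*(\mathbf 1,\mathbf 1)=H^*(BH)=\mathbb C[c],\qquad \deg c=4,\\ \mathrm{Ext}^i(\mathbf 1,\mathsf S W_{(0,k)})=0\quad\text{if } i=1\text{ or }k\text{ is odd}.\end{gathered}\tag{1}$$
The vanishing for $i=1$ is semisimplicity of the Satake heart. For odd $k$ and F(4), the support lies in the other component. For odd $k$ and G(3), the centre of $H$ acts on the twisted sheaf by $-1$.

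### Fusion

Over $\mathbb A^m$, replace $t^n$ in the definition of $K_n$ by $\prod(t-z_i)^{n_i}$, with $n_i$ large and even. This gives a flat group scheme acting on the Beilinson–Drinfeld Grassmannian. Its fibre is $\prod K_{n_i}$ at distinct points and $K_{\sum n_i}$ on the main diagonal.

The proof of Lemma 2 works in this family. The transition functors are composites of forgetful functors and relative Fourier transforms, so they commute with operations on the base.

The fusion $X_1\star X_2$ is the nearby cycles of $X_1\boxtimes X_2$ at $z_1=z_2$. It is thus computed on finite-dimensional varieties. It is t-exact over $\mathbb C$, is defined over $R$, and commutes with change of coefficients. For F(4), the comparison with global nearby cycles is in [FTY, §4.1].

We recall Deligne's construction of the constraints (cf. [BFS]). A bracketing of $m$ letters gives coordinates $u_1,\dots,u_{m-1}$ at a corner of the Fulton–MacPherson compactification. The bracketed product is the iterated nearby cycles in these coordinates, taken innermost first. Taking nearby cycles only in the overall scale gives a family $\Theta(X_1,\dots,X_m)$ over the configuration space.

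Joint nearby cycles in $r$ of the variables are formed using the universal cover of $(\mathbb C^\times)^r$. They are constructible over the group ring of $\mathbb Z^r$. Suppose the following hold.

- (i) The families $\Theta$ are locally constant.
- (ii) The canonical maps from joint to iterated nearby cycles, in any order, are invertible after localizing at each system of monodromy eigenvalues that occurs in iterated nearby cycles.
- (iii) The specialization map $X\to X\star\mathbf 1$ of the family $\mathrm{Av}_!(X\boxtimes\delta)$ is invertible. Here $\delta$ is the skyscraper at the base point.

Then the bracketed products are the fibres of $\Theta$ at tangential base points, compatibly with substitution. Parallel transport defines the associator and the braiding. Homotopies of paths give the pentagon and hexagon identities, and $\mathbf 1$ is a unit.

**Lemma 4.** *Conditions (i)–(iii) hold in $\mathcal C_0$ and in $\mathcal C_R$. The functor $\mathsf S$ is braided monoidal, and $W*X\cong\mathsf S(W)\star X$ naturally.*

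*Proof.* Call a family *acyclic* if, after any base change, tensoring with it commutes with $!$- and $*$-extension from locally closed subsets of the base. This is universal local acyclicity. The nearby cycles of such a family are its restrictions, with trivial monodromy.

The condition defining $Z_0$ is closed in families. So the unit object over $\mathbb A^m$ is a clean extension after any base change, and is acyclic.

A Hecke functor at $z_i$ is linear over the base, and has linear adjoints on both sides. It therefore commutes with nearby cycles and preserves acyclic families. Hence $\boxtimes\,\mathsf S(W_i)$ extends to an acyclic family over $\mathbb A^m$. Its restriction to the diagonal is $\mathsf S(\bigotimes W_i)$, by fusion in the Satake categories.

This proves (i)–(iii) for the objects $\mathsf S(W)$, and shows that $\mathsf S$ is braided monoidal.

The decomposition theorem, applied to the right convolution, shows that $\mathsf S(W_x)$ is a sum of shifted simple objects. By Lemma 1(d), its costalk at $x$ has rank one, and its costalks at $y>x$ vanish. So
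$$\mathsf S(W_x)=\mathrm{IC}_x[s_x]\oplus(\text{shifts of }\mathrm{IC}_y\text{ with }y<x)\tag{2}$$
for some integer $s_x$. In particular these objects generate $\mathcal C_0$. Conditions (i)–(iii) follow in $\mathcal C_0$ by taking cones. The last assertion follows because $(W*\mathbf 1)\star X=W*(\mathbf 1\star X)$.

Over $R$, all the monodromies are unipotent modulo $\varepsilon$. The localization in (ii) is therefore at the maximal ideal generated by $\varepsilon$ and the augmentation ideal. Each condition says that certain maps of finitely generated complexes over a local ring are invertible. This follows from the case of $\mathcal C_0$ by Nakayama's lemma. ∎

## 5. The Ext-algebra at level zero

Consider the Plancherel algebra of [BZSV]:
$$A=\bigoplus_x\mathrm{Ext}^*(\mathbf 1,\mathsf SW_x)\otimes W_x^*.$$
It is a graded $M$-algebra, and
$$\mathrm{Ext}^*(\mathsf SW,\mathsf SW')=(\mathrm{Hom}(W,W')\otimes A)^M .$$
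By Lemma 4 and the Eckmann–Hilton argument, $A$ is supercommutative for the total parity, which is the degree plus the coefficient parity. By (1), $A^M=\mathbb C[c]$.

**Proposition 5.** *We have $\mathsf S(W_x)=\mathrm{IC}_x$. Hence $A^{<0}=0$ and $A^0=\mathbb C$.*

*Proof.* Let $I$ be the largest $M$-stable ideal with $I^M\subset(c)$. It is homogeneous, and it contains $c$ and all nilpotents. The quotient $B=A/I$ is commutative and has no nonzero proper $M$-stable ideal.

We claim that $\operatorname{Spec}B$ is a homogeneous space. Since $B$ has countable dimension, it has a $\mathbb C$-point. If $J$ is the stabilizer of this point, then $B\subset\mathbb C[M/J]$. Choose a finitely generated stable subalgebra $B_1\subset B$ with the same stabilizer, so that $M/J$ is open in $\operatorname{Spec}B_1$. The ideal of the boundary generates the unit ideal of $B$. Hence $\operatorname{Spec}B=M/J$, and $J$ is reductive by Matsushima's theorem.

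Reduction modulo $I$ gives surjections
$$\mathrm{Ext}^*(\mathsf SW,\mathsf SW')\to\mathrm{Hom}_J(W,W')$$
with homogeneous kernels. By (2), each $\mathrm{IC}_x$ is cut out, up to shift, by an idempotent matrix over $A^0$. So it gives a $J$-module $E_x$. This module is nonzero, because the trace of the idempotent lies in $(A^0)^M=\mathbb C$, so its rank is constant on $\operatorname{Spec}A$.

For a finite set of $x$, the semisimple algebra $\mathrm{End}_J(\bigoplus E_x)$ is a graded quotient of $\mathrm{Ext}^*(\bigoplus\mathrm{IC}_x,\bigoplus\mathrm{IC}_x)$. It is nonnegatively graded, hence concentrated in degree zero. So the $E_x$ are simple and pairwise non-isomorphic.

Every simple $J$-module occurs in some $M$-module. So the $E_x$ form a basis of the representation ring of $J$. By (2), restriction from $M$ to $J$ is an isomorphism of representation rings. Therefore $J$ is connected and has the same rank and Weyl group as $M$. Thus $J=M$, and $\mathsf S(W_x)=\mathrm{IC}_x[s_x]$.

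Finally, $W_x$ is self-dual. So $\mathbf 1$ is a summand of $\mathrm{IC}_x\star\mathrm{IC}_x[2s_x]$. Since fusion is t-exact, $s_x=0$. ∎

**Proposition 6.** *The algebra $A$ is the polynomial algebra $\mathrm{Sym}(V)$, with $V$ in degree 1 and of odd coefficient parity.*

*Proof. Step 1: a Poisson bracket.* Let $A_\hbar$ be the $\sigma_0$-equivariant version of $A$. By Lemma 3(a), it is a flat deformation of $A$. So $A$ has an invariant Poisson superbracket of degree $-2$.

By [BF], the corresponding algebra for the loop-rotation equivariant Satake category of $G$ is the graded enveloping algebra $U_\hbar(\check{\mathfrak g})$. Its invariants are $H^*_{G\times\mathbb G_m}(\mathrm{pt})$. Right convolution maps it to $A_\hbar$ as a quantum moment map. After rescaling $\hbar$, we obtain an equivariant map $\mu:\check{\mathfrak g}\to A^2$ with
$$\{\mu(\xi),a\}=\xi\cdot a\qquad(a\in A).\tag{3}$$
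The map $\mu$ is nonzero, because the restriction $H^4(BG)\to H^4(BH)$ is nonzero.

*Step 2: $\mu$ is quadratic.* Take $x=(\lambda,k)$ with $\lambda$ regular and $k>0$. Lemmas 1(a) and 3(b) give
$$\big(\mathrm{End}(W_x)\otimes(A^2/A^1A^1)\big)^M=0 .$$
Since $\check{\mathfrak g}\subset\mathrm{End}(W_x)$, the representation $\check{\mathfrak g}$ does not occur in $A^2/A^1A^1$. So $\mu(\check{\mathfrak g})\subset A^1A^1$. By (3), any element that Poisson-commutes with $A^1$ is $\check G$-invariant.

*Step 3: splitting.* The bracket is a scalar-valued form on $A^1$. Its radical lies in $(A^1)^{\check G}$, which is zero by (1). The isotypic components of $A^1$ are finite-dimensional, and all representations of $M$ are self-dual. So the form is nondegenerate on any finite sum $V'$ of isotypic components.

The operators $\{v,-\}$, for $v\in V'$, supercommute and lower the degree. Together with multiplication by $V'$, they satisfy the canonical commutation relations. Hence
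$$A=\mathrm{Sym}(V')\otimes A',\tag{4}$$
where $A'$ is their joint kernel and $\mathrm{Sym}$ is taken in the super sense.

*Step 4: identifying $A^1$.* By (4), $\mathrm{Sym}(V')^M\subset\mathbb C[c]$. If $V'$ had an anticommuting part, its top exterior power would be a nonzero nilpotent invariant. So $\mathrm{Sym}(V')$ is a polynomial algebra.

Its invariants have transcendence degree at most one, and $M$ is semisimple. Hence $\dim V'\le\dim M+1$, which is $25$ for F(4) and $18$ for G(3). We may therefore take $V'=A^1$.

Let $W'\otimes W''$ be an irreducible summand of $A^1$. The $\check G$-module $W'$ is nontrivial, so $\dim W'\ge7$. All representations of $\check G$ are orthogonal, and $A$ has no invariants of degree 2. So $\dim W''$ is even.

We have $A^1\ne0$ by Steps 1 and 2. The dimension bound leaves only $\mathbb C^7\otimes\mathbb C^2$ and, for F(4), $\mathbb C^8\otimes\mathbb C^2$. For F(4), the object $\mathsf S(\mathbb C^7\otimes\mathbb C^2)$ lives on the non-neutral component of $\mathrm{Gr}$. Hence $A^1=V$ in both cases.

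*Step 5: $A'=\mathbb C$.* By Step 2, $A'\subset A^{\check G}$. By (1), it contains only odd-dimensional irreducible representations of $SL_2$.

The entries of the Gram matrix generate a subalgebra $\mathrm{Sym}(S^2\mathbb C^2)\subset\mathrm{Sym}(V)^{\check G}$. It contains a quartic invariant, so $\mathrm{Sym}(V)^M=A^M$. It also contains every odd-dimensional irreducible representation of $SL_2$. By (4), a nonzero $A'^{>0}$ would then produce further invariants, which is impossible. ∎

## 6. Level zero and formal level

We use dequantization [Dr, BN]. The KZ associator $\Phi$ identifies the pro-unipotent completion of the operad of parenthesized braids with the completed operad of parenthesized chord diagrams. This has the following consequence.

Let an $R$-linear braided category have finitely generated Hom modules, and suppose pure braid groups act unipotently modulo $\varepsilon$. Then the same tensor product carries a symmetric structure and natural endomorphisms $\Xi_{X,Y}$ of $X\star Y$. The operators $\Xi$ are symmetric, are nilpotent modulo $\varepsilon$, and satisfy the Leibniz rule in each variable. The original braiding is $\mathrm{flip}\circ e^{\Xi/2}$, and the original associator is $\Phi(\Xi_{12},\Xi_{23})$. The construction is functorial.

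By Lemma 4 and Proposition 5, pure braids act trivially on products of simple objects of $\mathcal A_0$. So dequantization applies to $\mathcal A_0$ and to the flat objects of $\mathcal A_R$. We use the resulting symmetric structures in this section.

### 6.1. The special fibre

The tensor product of $\mathcal A_0$ is exact, and its semisimple objects form $\mathrm{Rep}(M)$. Extensions of dualizable objects are dualizable, so $\mathcal A_0$ is rigid. Lengths of tensor powers grow at most exponentially.

By Deligne's theorem [De], $\mathcal A_0$ is the representation category of an affine supergroup $\mathcal G$. This supergroup is an extension of $M$ by a pro-unipotent supergroup $\mathcal U$.

The natural algebra map $H^*(\mathcal U,\mathbb C)\to A$ is bijective in degree 1. By Proposition 6, $\mathcal U^{\rm ab}$ is the odd vector space $V$, and $H^2(\mathcal U^{\rm ab})=S^2V\to H^2(\mathcal U)$ is injective. The five-term exact sequence gives $[\mathcal U,\mathcal U]=[\mathcal U,[\mathcal U,\mathcal U]]$. Hence $\mathcal U=\mathcal U^{\rm ab}$.

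Since $M$ is simply connected, $\mathcal A_0=\mathrm{Rep}(\mathfrak s_0)$. The map $H^*(\mathcal U)=\mathrm{Sym}(V)\to A$ is now bijective in all degrees. Therefore $D^b\mathcal A_0\simeq\mathcal C_0$.

### 6.2. Lifting projectives

The objects $\Lambda V\otimes W$ are projective generators of $\mathcal A_0$. They are also injective, and they form a tensor ideal. By §6.1 they have no higher self-extensions in $\mathcal C_0$.

Each therefore lifts modulo all powers of $\varepsilon$, within a fixed finite model and a fixed stratification. Complexes constructible for a fixed stratification are representations of the exit-path category in perfect complexes. So compatible lifts define flat objects $Q\in\mathcal A_R$.

For flat $X$, Nakayama's lemma shows that $\mathrm{RHom}(Q,X)$ and $\mathrm{RHom}(X,Q)$ are free $R$-modules in degree zero. Their reductions are the Hom spaces in $\mathcal A_0$.

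Every object of $\mathcal A_R$ is an extension of a flat object by finitely many objects of $\mathcal A_0$. So $\mathrm{Ext}^{>0}_{\mathcal C_R}(Q,\mathcal A_R)=0$. By Nakayama's lemma, every object is a quotient of some $Q$. Hence $D^b\mathcal A_R\simeq\mathcal C_R$.

### 6.3. Lifting the fibre functor

The commutative algebra $\mathcal O_0=\mathbb C[\mathcal G]$ is a direct sum of projectives of $\mathcal A_0$. Let $\mathcal O$ be the sum of their lifts. By §6.2, lifting the multiplication modulo successive powers of $\varepsilon$ is governed by the Harrison complex of $\mathcal O_0$ inside $\mathrm{Ind}\,\mathcal A_0$.

By Frobenius reciprocity, this is the ordinary Harrison complex of the smooth superalgebra $\mathbb C[\mathcal G]$, with coefficients in the residue field at the identity. Its only cohomology is $H^1=\mathfrak s_0$.

So the multiplication lifts to all orders, and with it the unit. All derivations lift too. They form a Lie superalgebra $\mathfrak s'$, free over $R$, with reduction $\mathfrak s_0$.

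For flat $X$, put $\omega(X)=\mathrm{Hom}(\mathbf 1,\mathcal O\star X)$. This is an $\mathfrak s'$-module, free of finite rank over $R$. The maps $\omega(X)\otimes\omega(Y)\to\omega(X\star Y)$ are invertible modulo $\varepsilon$. So $\omega$ is symmetric monoidal.

By Whitehead's lemmas, $\mathfrak s'=(\mathfrak m\oplus V)\otimes R$, and only the bracket $S^2V\to\mathfrak m$ is deformed. The space $\mathrm{Hom}_M(S^2V,\mathfrak m)$ is two-dimensional, and the Jacobi identity is a linear condition on it. The bracket of $\mathfrak s$ satisfies this condition, while its $\mathfrak{sl}_2$-component alone does not. So the odd bracket of $\mathfrak s'$ is $\varphi$ times that of $\mathfrak s$, for some $\varphi\in\varepsilon R$.

The induced modules $U(\mathfrak s')\otimes_{U(\mathfrak m)}W$ are projective generators among the $\mathfrak s'$-modules finitely generated over $R$. By Nakayama's lemma they are the modules $\omega(Q)$, and $\omega$ is fully faithful on the $Q$. Hence $\omega$ extends to an equivalence $\mathcal A_R\simeq\mathrm{Rep}(\mathfrak s')$.

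### 6.4. The parameters

The natural derivations of $\omega$ are exactly $\mathfrak s'$, since this holds modulo $\varepsilon$. So $\Xi$ is an invariant even element of $\mathfrak s'\otimes\mathfrak s'$.

The coweight $h$ is dominant and central in $L$. For $m\ge1$, the stabilizer of $t^{mh}$ has reductive quotient $H$, so it acts trivially on the fibre of $\mathcal L$. Let $Y_m\in\mathcal A_R$ be the intermediate extension of the free rank-one object on this orbit. It is flat, it is absolutely simple after inverting $\varepsilon$, and its reduction has $W_{(mh,0)}$ as a constituent.

Consider the family of orbits through $((t-z_1)(t-z_2))^{mh}$. It is smooth over $\mathbb A^2$ and open in its closure. Along this section, the factorization trivialization of $\mathcal L$ has order $m^2(h,h)$ on the diagonal.

So the orbit of $t^{2mh}$ is open in the support of $Y_m\star Y_m$. The restriction to it has rank one, with monodromy $e^{2\pi i\varepsilon m^2(h,h)}$. After inverting $\varepsilon$, the object $Y_{2m}$ occurs once in $Y_m\star Y_m$, and
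$$\Xi\ \text{ acts on it by }\ 2\pi i\,\varepsilon\,m^2(h,h).\tag{5}$$

Suppose $\varphi=0$. Invariance under $V$ then forces the $\mathfrak m\otimes\mathfrak m$ component of $\Xi$ to vanish. So $\Xi$ is nilpotent, contradicting (5).

Hence $\varphi\ne0$, and $\mathfrak s'=R\,\mathfrak m\oplus R\sqrt\varphi\,V$. Since $\mathfrak s$ is simple, $\Xi=u\Omega$ for a scalar $u$. Integrality of the odd component shows that $\varphi$ divides $u$.

The simple $\mathfrak s$-module corresponding to $Y_m$ is a quotient of the module induced from $W_{(mh,0)}$. Its highest weight is therefore $mh+O(1)$, and its Casimir eigenvalue is $C_m=m^2(h,h)+O(m)$. On the constituent $Y_{2m}$, the tensor $\Omega$ acts by
$$\tfrac12(C_{2m}-2C_m)=m^2(h,h)+O(m).$$
Comparing with (5) as $m\to\infty$ gives $u=2\pi i\varepsilon$.

Thus $\varphi$ is $\varepsilon$ times a unit. Units of $R$ have square roots, so $\mathfrak s'=\mathfrak s_R$ and $\Xi=2\pi i\varepsilon\Omega$. This proves part 4 of the Theorem.

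Modulo $\varepsilon$, we have $\Xi=2\pi i\,\Omega_{\bar1}$ and $[\Xi_{12},\Xi_{23}]=0$. So the associator is trivial. This proves part 3. ∎

## 7. Irrational levels

*Proof of part 1.* Let $\mathbb K$ be an algebraic closure of $\mathbb C((\varepsilon))$. Since $q$ is transcendental, there is an isomorphism of abstract fields $\tau:\mathbb K\to\mathbb C$ with $\tau(e^{\pi i\varepsilon})=q$.

The constructible category depends only on the coefficient ring and the monodromy. So $\tau$ gives a flat change of coefficients $\mathcal C_R\to\mathcal C_\kappa$. It is t-exact, and it commutes with RHom and with nearby cycles.

As $q$ is not a root of unity, a relevant orbit carries an object of $\mathcal C_\kappa$ exactly when its stabilizer acts trivially on the fibre of $\mathcal L$. So every simple object of $\mathcal A_\kappa$ comes from a flat object of $\mathcal A_R$. Conditions (i)–(iii) of §4 therefore hold in $\mathcal C_\kappa$, and change of coefficients is braided monoidal.

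By §6.2, the objects $Q\otimes_\tau\mathbb C$ are projective generators of $\mathcal A_\kappa$, with no higher Ext groups to $\mathcal A_\kappa$ in $\mathcal C_\kappa$. Hence $D^b\mathcal A_\kappa\simeq\mathcal C_\kappa$. The braided category $\mathcal A_\kappa$ is determined by these projectives. By part 4, it is the scalar extension along $\tau$ of the Drinfeld category of $(\mathfrak s,2\pi i\varepsilon\Omega)$.

Geer's theorem [Ge] covers the Lie superalgebras of types A–G. It identifies the finite free modules of this Drinfeld category with those of the $\varepsilon$-adic Drinfeld–Jimbo algebra with parameter $e^{\pi i\varepsilon}$. The identification is braided monoidal and preserves weights.

Every finite-dimensional weight module over $\mathbb C((\varepsilon))$ contains a stable $R$-lattice. Indeed, only finitely many normally ordered monomials in the raising and lowering generators act nontrivially on a weight basis. Every such module over $\mathbb K$ is defined over a finite extension of $\mathbb C((\varepsilon))$, so it is a summand of a module extended from $\mathbb C((\varepsilon))$. The scalar extension along $\tau$ is therefore all of $\mathrm{Rep}_q(\mathfrak s)$. ∎

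*Proof of part 2.* For transcendental $q$, the preceding proof also gives $\mathcal C_\kappa\simeq D^b\mathrm{Rep}(\mathfrak s)$, because $\mathfrak s$ is defined over $\mathbb Q$.

If $\kappa$ is algebraic and irrational, then $q=(-1)^\kappa$ is transcendental by the Gelfond–Schneider theorem.

If $\kappa$ is transcendental, choose $\kappa'$ such that both $\kappa'$ and $e^{\pi i\kappa'}$ are transcendental. Choose an automorphism of $\mathbb C$ sending $\kappa$ to $\kappa'$. The data $(\mathrm{Gr},\mathcal L,\Gamma,\chi)$ are defined over $\mathbb Q$. So, in the D-module description, this automorphism gives a semilinear t-exact equivalence $\mathcal C_\kappa\simeq\mathcal C_{\kappa'}$. It also gives a semilinear autoequivalence of $\mathrm{Rep}(\mathfrak s)$. Conjugating the equivalence at $\kappa'$ by these gives a $\mathbb C$-linear t-exact equivalence $\mathcal C_\kappa\simeq D^b\mathrm{Rep}(\mathfrak s)$. ∎
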